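\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\U{{\mathcal U}}
\def\LL{{\mathcal L}}
\def\ve{\varepsilon}
\def\vp{\varphi}
\def\v{\vskip 1em}
\def\endproof{\hfill$\Box$\goodbreak}

\begin{document}
\title{\bf Structurally Stable Shell Crossing\\ for the Vlasov--Poisson System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Solutions of the Vlasov--Poisson system with cold initial data can reach infinite density in finite time, when particles overtake each other. In every space dimension, and without symmetry assumptions, we prove that the solution continues past a nondegenerate first singularity, into a regime with several streams. The continuation is unique in a class of Lagrangian solutions, and the picture persists under small perturbations of the data. In one dimension, uniqueness holds among all compactly supported measure solutions.
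\end{abstract}

\section{Introduction}
The Vlasov--Poisson system
\begin{equation}\label{VP}
f_t+v\cdot\nabla_xf+\kappa\,(K*\rho)\cdot\nabla_vf=0,\qquad
\rho=\int f\,dv,\qquad K(x)=\frac{x}{|S^{d-1}|\,|x|^d},
\end{equation}
describes a collisionless medium in $\R^d$, either self-gravitating ($\kappa<0$) or charged ($\kappa>0$). Cold dark matter and cold electron beams correspond to data
\begin{equation}\label{cold}
f(0,x,v)=m(x)\,\delta\bigl(v-v_0(x)\bigr).
\end{equation}
For a while the solution keeps this form and solves the pressureless Euler--Poisson equations. Then particles may overtake each other, and $\rho$ becomes unbounded. This event is called {\it shell crossing}. It is the starting point of Zel'dovich's theory of pancakes \cite{Z,ASZ}.

The problem we address is whether a solution exists after this time, and whether it is determined by the data. The existence theories in \cite{P,LP,ACF} require $f$ to be a function. The uniqueness theorems in \cite{L,Mi} require a bounded or almost bounded density. Results on cold data, such as \cite{ZF,S}, stop at the first crossing. Beyond it, there are formal and numerical studies \cite{C,RFH,SCT}, surveyed in \cite{R}. For $d=1$, global weak solutions exist \cite{ZM}. They are unique while $\rho$ is bounded \cite{H}, but not in general \cite{MMZ}. For $d\geq2$ we know of no earlier construction past shell crossing without symmetry.

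Our approach follows the analysis of the variational wave equation by Bressan, Huang and Yu \cite{BHY}, which builds on \cite{BZ,BC}. There the solution is written as a regular function of characteristic labels. Singularities arise only because the map from labels to physical space ceases to be invertible, and they are stable when the vanishing of its Jacobian is nondegenerate. For (\ref{VP}) there is a further difficulty. The force is nonlocal, and it is not Lipschitz continuous once this map folds.

To deal with this, we slice the mass into hypersurfaces, called layers, which remain regular while they pass through each other. Nondegeneracy forces each particle to cross each layer transversally. After integration in time, the linearized force then loses only a logarithm of a derivative. We absorb this loss by a H\"older exponent which decreases in time, a device familiar from \cite{BaC}. The idea that the force inside a young pancake is nearly one-dimensional appears, at a formal level, in \cite{SCT}.

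Section~2 introduces the Lagrangian formulation and states the continuation theorem. Section~3 contains the estimates on layers, and Section~4 the proof of the theorem. In Section~5 we exhibit open sets of smooth data which go through shell crossing, and we improve the uniqueness statement for $d=1$.

Our results cover a short time interval after the first crossing. Global continuation is not addressed. For $d\geq2$, we do not prove uniqueness among all measure solutions.

\section{Review of the equations}
Let $d\geq1$, let $\Omega\subset\R^d$ be a closed ball, and let $m\geq0$ be a $C^2$ function supported in its interior. H\"older seminorms are computed on pairs of points at distance $\leq1$. The norm $\|\cdot\|_{Lip}$ is the supremum plus the Lipschitz constant.

Call $X(t,a)$ the position of the particle with label $a\in\Omega$, and set $V=X_t$. We consider the Cauchy problem
\begin{equation}\label{lag}
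X_{tt}=\kappa F[X],\qquad X(0)=X_0,\quad V(0)=V_0,
\end{equation}
where
$$F[X](t,a)\doteq\int K\bigl(X(t,a)-X(t,b)\bigr)\,m(b)\,db .$$
For the maps considered below, and for every $a$, this integral converges absolutely at a.e.~time and is uniformly bounded. By the chain rule, the image $f(t)$ of the measure $m\,da$ under $(X,V)(t,\cdot)$ then solves (\ref{VP}) in the sense of distributions. The data (\ref{cold}) correspond to $X_0(a)=a$, $V_0=v_0$. More generally, data are called {\it single-stream} if $X_0$ is one-to-one and $\det DX_0\neq0$ on $\Omega$.

The configuration at the instant of crossing is described by a pair $X_*,V_*\in C^1(\Omega;\R^d)$, on which we assume
\begin{itemize}
\item[{\bf (A)}] The map $X_*$ is one-to-one. At every point in the support of $m$,
$$\det DX_*=0\qquad\Longrightarrow\qquad \frac d{ds}\det(DX_*+sDV_*)\Big|_{s=0}\neq0 .$$
\end{itemize}
We denote by $\U_\eta$ the set of maps $X\in C^1([0,T]\times\Omega;\R^d)$ such that $V=X_t$ is Lipschitz continuous, $\sup_t\|X(t)\|_{C^{1,\alpha}}<\infty$ for some $\alpha>0$, and
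\begin{equation}\label{class}
\|X(t)-X_*\|_{C^1}+\|V(t)-V_*\|_{Lip}\leq\eta\qquad\hbox{for all }t\in[0,T].
\end{equation}
These maps need not be one-to-one.
\v
{\bf Theorem 1.} {\it Assume {\bf (A)}, and let $\alpha_1\in(0,1)$ and $M_0$ be given. For every $\eta>0$ sufficiently small there exist $\eta',T>0$ with the following property. If $|\kappa|\leq1$ and the single-stream data $(X_0,V_0)$ satisfy
\begin{equation}\label{data}
\|X_0\|_{C^{1,\alpha_1}}+\|V_0\|_{C^{1,\alpha_1}}\leq M_0,\qquad
\|X_0-X_*\|_{C^1}+\|V_0-V_*\|_{C^1}\leq\eta',
\end{equation}
then (\ref{lag}) has exactly one solution $X\in\U_\eta$ on $[0,T]$. This solution depends continuously on such data, from $C^1\times C^1$ into $C^0([0,T];C^1)$.}
\v
{\bf Remark 1.} The time $T$ does not depend on how small $|\det DX_0|$ is. Suppose that a single-stream solution $(X,V)$ stays bounded in $C^{1,\alpha_1}$ and, as $t\to T_*-$, converges to a pair satisfying {\bf (A)}. Applying Theorem~1 from a time just before $T_*$, we continue it beyond $T_*$.

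\section{Estimates along a trajectory}
\subsection{Layers.}
Given $b_*\in{\rm supp}\,m$, set $A=DX_*(b_*)$ and $B=DV_*(b_*)$. We call $b_*$ {\it regular} if $\det A\neq0$, and {\it critical} otherwise. In the critical case, {\bf (A)} yields orthonormal coordinates $a=(a_1,a')$ and $x=(x_1,x')$ in which
$$A={\rm diag}(0,A'),\qquad\det A'\neq0,\qquad B_{11}\neq0 .$$
Let $\vartheta>0$ be small, depending on $A,B$. Choose $\varrho\leq1/10$ so that $|DX_*-A|+|DV_*-B|\leq\vartheta$ on the ball $B(b_*,7\varrho)\subset\Omega$.

Finitely many balls $B(b_k,\varrho_k)$ of this kind, called charts, cover ${\rm supp}\,m$. A smooth partition of unity gives $m=\sum_km_k$. We take $\eta$ so small that every $X\in\U_{2\eta}$ satisfies, with $A,B,\vartheta$ belonging to the $k$-th chart,
\begin{align}
&|DX-A|+|DV-B|\leq2\vartheta&&\hbox{a.e.~on }B(b_k,7\varrho_k),\label{near}\\
&|X(s,a)-X(s,b)|\geq c_0>0&&\hbox{if }b\in B(b_k,\varrho_k),\ a\notin B(b_k,2\varrho_k).\label{far}
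\end{align}
The second property uses the injectivity of $X_*$.

Set $\gamma\doteq1/(4d+2)$. Let $0<\alpha_0\leq\gamma/4$, $\lambda\geq1$, and $\alpha(s)\doteq\alpha_0-\lambda s$. We work on an interval $[0,t]$ where $\alpha(s)\geq\alpha_0/2$, so that $t\leq1$. Throughout this section we assume
\begin{equation}\label{M}
X\in\U_{2\eta},\qquad\|X(s)\|_{C^{1,\alpha(s)}}\leq M\quad\hbox{for }s\in[0,t].
\end{equation}
Constants implied by $\lesssim$ may depend on $X_*,V_*,m,\alpha_0,M$. They never depend on $\lambda$, on $t$, or on the regularization parameter $\ve$.

Let $g$ be $m_k$ or one of its first derivatives. We estimate the following blocks.
\begin{itemize}
\item For a regular chart, $F_g[X](s,a)\doteq\bigl(K*j_\ve*X(s)_\#g\bigr)(X(s,a))$. Here $j_\ve$ is a standard even mollifier, omitted if $\ve=0$, and $X_\#g$ is the image of $g\,db$.
\item For a critical chart,
$$F_g[X](s,a)\doteq\int K\bigl(X(s,a)-X(s,b)\bigr)\,\chi(a_1-b_1)\,g(b)\,db,$$
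where $0\leq\chi\leq1$, $|\chi'(y)|\lesssim1/|y|$ and $\int|\chi'|\lesssim1$.
\end{itemize}
Taking $\ve=0$ and $\chi\equiv1$ one has $F=\sum_kF_{m_k}$. In a regular chart $X(s)$ is a diffeomorphism, so the Schauder estimates \cite[Chapter 4]{GT} give, for any density $G$ supported in the chart,
\begin{equation}\label{Sch}
\|K*j_\ve*X(s)_\#G\|_{C^{1,\alpha(s)}}\lesssim\|G\|_{C^{\alpha(s)}} .
\end{equation}

Now fix a critical chart. The {\it layer} with index $l$, $|l-b_{k,1}|\leq\varrho_k$, is the image of $b'\mapsto X(s,l,b')$. By (\ref{near}) it is a graph $x_1=H(s,l,x')$ of class $C^{1,\alpha(s)}$, and its normal $\nu\doteq(1,-\nabla_{x'}H)$ equals $e_1+O(\vartheta)$. We extend $H$ to all $x'\in\R^{d-1}$, with comparable bounds on $\nabla_{x'}H$. If $d=1$, a layer is a point and $\nu=1$.

Let $a\in B(b_k,3\varrho_k)$ and $r\doteq|a_1-l|>0$. By (\ref{near}) there is a unique label $p=p(s,a)=(l,p')$ in $B(b_k,7\varrho_k)$ with $X'(s,p)=X'(s,a)$. It satisfies
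\begin{equation}\label{p}
|p'-a'|=O(\vartheta r),\qquad|D_ap|\lesssim1,\qquad|\partial_sp|\lesssim r .
\end{equation}
The height of the particle above the layer is
$$\zeta(s,a)\doteq X_1(s,a)-H\bigl(s,l,X'(s,a)\bigr).$$
Differentiating, with $\nu$ evaluated at the point $X(s,p)$, we find $\nabla_a\zeta=\nu\cdot DX(s,a)$ and
\begin{equation}\label{trans}
\partial_s\zeta=\nu\cdot\bigl(V(s,a)-V(s,p)\bigr)=(a_1-l)\bigl(B_{11}+O(\vartheta)\bigr).
\end{equation}
Thus $\zeta$ is monotone in time, with speed comparable to $r$. The particle crosses the layer at most once. Moreover, for $\alpha\in[\alpha_0/2,\alpha_0]$,
\begin{equation}\label{int}
\int_0^t|\zeta|^{\alpha-1}ds\lesssim t^\alpha r^{\alpha-1},\qquad
{\rm meas}\{s\,;\ |\zeta|\leq\delta\}\lesssim\delta/r .
\end{equation}

\subsection{The force.}
For a density $G$ supported in the chart, the field of one layer is
$$E[G](x)\doteq\int K\bigl(x-X(s,l,b')\bigr)G(l,b')\,db'=\int K\bigl(x-(H(y'),y')\bigr)\widehat G(y')\,dy',$$
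where $\widehat G(X'(s,l,b'))=G(l,b')/|\det D_{b'}X'|$. The next lemma is classical potential theory. We include the proof because we need uniform constants.
\v
{\bf Lemma 1.} {\it Let $\alpha=\alpha(s)$ and $x=(H(x')+\zeta,x')$ with $\zeta\neq0$. Then
\begin{equation}\label{lay}
|E[G](x)|\lesssim\|G\|_{C^\alpha},\qquad|\nabla^nE[G](x)|\lesssim\|G\|_{C^\alpha}|\zeta|^{\alpha-n}\quad(n=1,2).
\end{equation}
The one-sided limits on the layer exist, and $E^+-E^-=\widehat G\,\nu/|\nu|^2$.}
\v
{\bf Proof.} For $d=1$ this is immediate. For $d\geq2$, in the integral for $\nabla^nE$ we first replace $\widehat G(y')$ by $\widehat G(x')$. We then replace $H$ by its tangent plane at $x'$. With $y=y'-x'$, the two errors are bounded by a multiple of $\|G\|_{C^\alpha}$ times
$$\int_{\R^{d-1}}\frac{|y|^\alpha\,dy}{(|\zeta|+|y|)^{d-1+n}}+\int_{\R^{d-1}}\frac{|y|^{1+\alpha}\,dy}{(|\zeta|+|y|)^{d+n}}\lesssim|\zeta|^{\alpha-n}.$$
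What remains is a multiple of the integral of $\nabla^nK$ over a hyperplane not containing the origin. This is zero, since $K$ is divergence and curl free there.

Integrating $\nabla E$ in the $x_1$ direction from $|\zeta|=1$, we obtain the bound on $E$ and the one-sided limits. The jump is determined by ${\rm curl}\,E=0$ and by the fact that ${\rm div}\,E$ is the measure $\widehat G\,dx'$ on the layer.\endproof
\v
Without using cancellations, the integral $E[g]$ is bounded by $C\log(e+1/|\zeta|)$. By (\ref{trans}) this is integrable in $(s,l)$, which justifies the absolute convergence claimed in Section~2. Set $\omega(\delta)\doteq\delta\log(e+1/\delta)$.
\v
{\bf Lemma 2.} {\it Each block satisfies $|F_g|\lesssim1$. If $|X(s,a)-X(s,b)|\leq\delta$ for all $s$ in an interval $I$, then
\begin{equation}\label{LL}
\int_I|F_g(s,a)-F_g(s,b)|\,ds\lesssim\omega(\delta)+|a-b|\,|I| .
\end{equation}}

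{\bf Proof.} For a regular chart we use (\ref{Sch}). For a critical chart, boundedness follows from (\ref{far}) and (\ref{lay}). The change in the weight $\chi$ contributes $C|a-b||I|$. If both labels lie outside $B(b_k,3\varrho_k)$, the rest is $O(\delta)$ by (\ref{far}).

Otherwise, let $a\in B(b_k,3\varrho_k)$. By Lemma~1, the values of $E[g]$ at $X(s,a)$ and at $X(s,b)$ differ by $O(\delta|\zeta|^{\alpha(t)-1})$ if $|\zeta|\geq C\delta$, and by $O(1)$ otherwise. By (\ref{int}), the time integral is
$$\lesssim\delta\, r^{\alpha(t)-1}+\min\{1,\delta/r\}.$$
Integrating in $l$ we obtain (\ref{LL}).\endproof

\subsection{The linearized force.}
Let $\vp(s)$ be either $1$ or $t-s$. Given a continuous vector field $Y(s,a)$, H\"older continuous in $a$, we define the variation $\LL^\vp[X,Y](a)$ of $\int_0^t\vp F_g[X]\,ds$ in the direction $Y$.

For a regular chart, it is the time integral of $\vp$ times
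\begin{equation}\label{R}
R\doteq\sum_i\Bigl(Y_i(s,a)\,\partial_iE[g]-\partial_iE[gY_i]\Bigr)\bigl(X(s,a)\bigr),
\end{equation}
where in this case $E[G]$ stands for $K*j_\ve*X_\#G$. For a critical chart and $a\notin B(b_k,2\varrho_k)$, we simply differentiate the kernel under the integral sign. For a critical chart and $a\in B(b_k,3\varrho_k)$, we set
\begin{equation}\label{Ldef}
\LL^\vp[X,Y](a)\doteq\int\chi(a_1-l)\left(\int_0^t\vp R\,ds+\vp(s_*)J\right)dl .
\end{equation}
Here $R$ is given by (\ref{R}), with the field of the layer $l$. If the particle does not cross this layer during $(0,t)$, then $J=0$. If it crosses at time $s_*$, then
\begin{equation}\label{J}
J\doteq\frac{\widehat g\,\nu}{|\nu|^2}\;\frac{\nu\cdot(Y(s_*,a)-Y(s_*,p))}{|\nu\cdot(V(s_*,a)-V(s_*,p))|},
\end{equation}
with $p,\nu,\widehat g$ evaluated at the crossing.

Consider a family of maps $X^\theta$ satisfying (\ref{M}), jointly $C^1$ in $(\theta,s,a)$, with $Y^\theta=\partial_\theta X^\theta$ bounded in $C^{\alpha(s)}$. We claim that
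\begin{equation}\label{var}
\int_0^t\vp\,\bigl(F_g[X^1]-F_g[X^0]\bigr)\,ds=\int_0^1\LL^\vp[X^\theta,Y^\theta]\,d\theta .
\end{equation}
Only the case (\ref{Ldef}) needs comment. Fix a layer, and regard $E[g](X^\theta(s,a))$ as a function of $(s,\theta)$. Away from the $C^1$ curve $\{\zeta=0\}$, its $\theta$-derivative is $R=O(|\zeta|^{\alpha(t)-1})$. By Lemma~1, it extends continuously to this curve from either side, with jump $\widehat g\nu/|\nu|^2$. Moreover $\partial_\theta\zeta=\nu\cdot(Y^\theta(a)-Y^\theta(p))$.

Insert a cutoff function of $\zeta$ vanishing near zero, integrate the $\theta$-derivative, and let the width of the cutoff tend to zero. By (\ref{trans}), the derivative of the cutoff produces the term $\vp(s_*)J$. Crossings at $s=0$ or $s=t$ do not contribute, because $\partial_\theta\zeta=0$ for a.e.~$\theta$ at which they occur. Integration in $l$, justified by (\ref{size}) below, gives (\ref{var}).

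The same computation applies to translations $X^\theta(s,b)=X(s,b+\theta e)$, with density $g(b+\theta e)$. These leave the weight $\chi(a_1-b_1)$ unchanged. For $g=m_k$ and any unit vector $e$ we obtain, a.e.~on every line in the direction $e$,
\begin{equation}\label{der}
\partial_e\int_0^t\vp F_g[X]\,ds=\LL^\vp[X,\partial_eX]+\int_0^t\vp F_{\partial_eg}[X]\,ds .
\end{equation}

To control the denominator in (\ref{J}) we shall use one more condition. It involves a parameter $\sigma\geq0$, and its implied constant is allowed in the estimates below.
\begin{itemize}
\item[{\bf (H)}] If $X(s,a)=X(s,b)$ and $r=|a-b|>0$, then for all $s'\in[0,t]$
$$\Bigl|\bigl(V(s',a)-V(s',b)\bigr)-\bigl(V(s,a)-V(s,b)\bigr)\Bigr|\lesssim\omega(r)\bigl(|s'-s|^\gamma+\sigma\bigr).$$
\end{itemize}
{\bf Lemma 3.} {\it Assume (\ref{M}), and let $\|Y(s)\|_{C^{\alpha(s)}}\leq N$ for $s\in[0,t]$.
\begin{itemize}
\item[(i)] Let $r_0$ be the supremum of $|a-b|$ over all pairs with $X(s,a)=X(s,b)$ for some $s\leq t$. Then
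$$|\LL^1|\lesssim N\bigl(t^{\alpha_0/2}+r_0^{\alpha_0/2}\bigr),\qquad|\LL^{t-s}|\lesssim Nt .$$
\item[(ii)] Assume also that {\bf (H)} holds, that $|Y_s|\leq N$, and that either $X(0)$ is one-to-one or $Y(0)=0$. Then, for $h=|a-\tilde a|\leq1$,
\begin{equation}\label{key}
|\LL^{t-s}(a)-\LL^{t-s}(\tilde a)|\lesssim N\Bigl[\bigl(\lambda^{-1}+t^{1/2}\bigr)h^{\alpha(t)}+\sigma\Bigr].
\end{equation}
\end{itemize}}

{\bf Proof. 1.} For a regular chart, or for labels outside $B(b_k,2\varrho_k)$, the linearized force is bounded in $C^{\alpha(s)}$ by $CN$ at each time. This follows from (\ref{Sch}), or from (\ref{far}) and $\int|\chi'|\lesssim1$. Both claims follow in these cases.

It remains to study (\ref{Ldef}). From now on $\alpha\doteq\alpha(t)$. By (\ref{lay}) and (\ref{p})--(\ref{int}),
\begin{equation}\label{size}
\int_0^t|R|\,ds\lesssim Nt^\alpha r^{\alpha-1},\qquad|J|\lesssim Nr^{\alpha-1}.
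\end{equation}
Since $J=0$ for $r>r_0$, this proves (i).
\v
{\bf 2.} By (i), in proving (ii) we may assume that $h$ is small and that $a,\tilde a\in B(b_k,3\varrho_k)$. Set $L\doteq\log(1/h)\geq1$. A tilde will denote quantities related to $\tilde a$. The decrease of the exponent enters through the inequality
\begin{equation}\label{gain}
(t-s)\,h^{\alpha(s)}=(t-s)\,e^{-\lambda L(t-s)}h^\alpha\leq\frac{h^\alpha}{\lambda L}.
\end{equation}
By (\ref{size}), the layers with $r\leq2h$ contribute $O(Nth^\alpha)$. On the other layers the weight $\chi$ changes by $O(h/r)$, which also contributes $O(Nth^\alpha)$.

Now fix a layer with $r>2h$, and set $\Delta\doteq hr^{\alpha-1}\leq h^\alpha$. We shall prove that the expression in parentheses in (\ref{Ldef}) changes by $O(NQ(r))$, where
$$Q(r)\doteq\frac{h^\alpha}{\lambda Lr}+t^{1/2}\Bigl[h^\alpha r^{\alpha-1}+hr^{\alpha-2}+r^{\alpha-2}\omega(r)(\Delta^\gamma+\sigma)\Bigr].$$
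This will suffice. Indeed, since $\alpha\leq\gamma/4$,
$$\int_h^1r^{\alpha-2}\omega(r)\Delta^\gamma dr\lesssim Lh^{\alpha+\gamma\alpha}\lesssim h^\alpha,$$
and therefore $\int_h^1Q\,dr\lesssim(\lambda^{-1}+t^{1/2})h^\alpha+\sigma$.
\v
{\bf 3.} Consider first the term $R$. The change of $Y(s,a)$ in (\ref{R}) contributes $O(Nth^\alpha r^{\alpha-1})$, by (\ref{lay}) and (\ref{int}).

Next we move the point where $\nabla E[g]$ and $\nabla E[gY_i]$ are evaluated. If $|\zeta|\geq Ch$, with $C$ large, then (\ref{lay}) bounds the resulting change by $O(Nh|\zeta|^{\alpha(s)-2})$. Otherwise $|\zeta|+|\tilde\zeta|\lesssim h$, and the change is $O(N|\zeta|^{\alpha(s)-1}+N|\tilde\zeta|^{\alpha(s)-1})$. In both cases it is
$$\lesssim Nh^{\alpha(s)}\,\frac{\Psi(\zeta/h)+\Psi(\tilde\zeta/h)}h,\qquad\Psi(y)\doteq\min\bigl\{|y|^{\alpha_0/2-1},\,|y|^{-3/2}\bigr\}.$$
Since $\Psi$ is integrable, (\ref{trans}) gives $\int h^{-1}\Psi(\zeta/h)\,ds\lesssim1/r$, and likewise for $\tilde\zeta$. Multiplying by $t-s$ and using (\ref{gain}), we obtain the first term of $Q$.
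\v
{\bf 4.} We now estimate the change in the crossing time. At a crossing $X(s,a)=X(s,p)$, and hence
$$DX(s,p)(a-p)=O(r^{1+\alpha}).$$
The vector $\nu$ is orthogonal to $\partial_iX(s,p)$ for $i\geq2$. Taking the inner product with $\nu$, we thus find $\nu\cdot\partial_1X(s,p)=O(r^\alpha)$. It follows that, at a crossing,
$$|\nabla_a\zeta|=|\nu\cdot DX(s,a)|\lesssim r^\alpha .$$

Extend the definition of $s_*$ by letting it be the point of $[0,t]$ where $|\zeta|$ is smallest. It is a continuous function on the segment $[a,\tilde a]$. Wherever it lies in $(0,t)$, its gradient is $O(r^{\alpha-1})$, by (\ref{trans}). Using (\ref{p}), we conclude that
\begin{equation}\label{shift}
|s_*-\tilde s_*|\lesssim\min\{t,\Delta\}\leq t^{1/2}\Delta^\gamma,\qquad|p(s_*,a)-p(\tilde s_*,\tilde a)|\lesssim h .
\end{equation}

Suppose that only one of the two particles crosses the layer, say $a$. If $\tilde s_*=t$, then $(t-s_*)|J|\lesssim Nt^{1/2}\Delta^\gamma r^{\alpha-1}$. If $\tilde s_*=0$, then $\zeta(0,\cdot)$ vanishes somewhere on $[a,\tilde a]$. In this case $X(0)$ is not one-to-one, so $Y(0)=0$. Hence $|Y(s_*)|\lesssim N\Delta$ and $(t-s_*)|J|\lesssim Nthr^{\alpha-2}$. Both bounds are $O(NQ)$.
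\v
{\bf 5.} Finally, suppose that both particles cross. We compare the factors of $(t-s_*)J$ one at a time, using (\ref{shift}).
\begin{itemize}
\item The change of $t-s_*$ contributes $O(Nt^{1/2}\Delta^\gamma r^{\alpha-1})$.
\item The quantities $\nu$ and $\widehat g$ change by $O(h^\alpha+\Delta)=O(h^\alpha)$, because $DX$ is H\"older continuous in the label and Lipschitz continuous in time. This contributes $O(Nth^\alpha r^{\alpha-1})$.
\item The difference $Y(s_*,a)-Y(s_*,p)$ changes by $O(Nh^{\alpha(s_*)}+N\Delta)$. By (\ref{gain}) this contributes
$$\lesssim N\frac{h^\alpha}{\lambda Lr}+Nthr^{\alpha-2}.$$
\item The difference $V(s_*,a)-V(s_*,p)$ changes by $O(h)$ when the labels are moved. By {\bf (H)}, it changes by $O(\omega(r)(\Delta^\gamma+\sigma))$ when the time is moved. Both denominators in (\ref{J}) are comparable to $r$, so this contributes
$$\lesssim Ntr^{\alpha-2}\bigl[h+\omega(r)(\Delta^\gamma+\sigma)\bigr].$$
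\end{itemize}
Each of these terms is $O(NQ)$, and the lemma is proved.\endproof

\section{Solutions past the first singularity}
{\bf Proof of Theorem 1. 1.} We regularize the force in a way that preserves the structure of layers. In a regular chart we use the block with mollifier $j_\ve$.

In a critical chart we take $\chi(y)=\chi_1(y/\ve)$, where $\chi_1$ is smooth, vanishes for $|y|\leq1$ and equals $1$ for $|y|\geq2$. We then average over small shears of the map $X$:
$$\int F_{m_k}[X^z]\,j_1(z)\,dz,\qquad X^z(s,b)\doteq X(s,b)+\ve\,b_1z .$$
This replaces $K$ with the kernel $\chi(a_1-b_1)\,K*j_{\ve|a_1-b_1|}$. The new kernel is smooth, with bounded derivatives, and its first derivatives are $O(\ve^{-2d})$.

Call $F^\ve$ the sum of all these terms. The equation $X_{tt}=\kappa F^\ve[X]$ is an ODE in $C^{1,\alpha_1}(\Omega)$, with a locally Lipschitz right hand side. Its solution $X=X^\ve$ continues as long as $DX$ is bounded, since $F^\ve[X]$ then grows at most linearly in $\|X\|_{C^{1,\alpha_1}}$.

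Choose $\alpha_0<\min\{\alpha_1,\gamma/4\}$ and $M=M_0+3$. We consider an interval $[0,t]$ on which
\begin{equation}\label{boot}
X\in\U_\eta,\qquad\|X(s)\|_{C^{1,\alpha(s)}}\leq M_0+2 .
\end{equation}
For $\ve$ small, all the maps $X^z$ satisfy (\ref{M}). Moreover $X^z(0)$ is one-to-one, because $X_0$ is bi-Lipschitz.
\v
{\bf 2.} We claim that each $X^z$ satisfies {\bf (H)} with $\sigma=0$. Let $X^z(s,a)=X^z(s,b)$ and $r=|a-b|$. Let $I$ be the interval with endpoints $s,s'$, and call $W$ the left hand side in {\bf (H)}.

During $I$, the images of $a$ and $b$ under $X$, or under any of its shears, stay within distance $Cr(|I|+\ve)$. Applying Lemma~2 to every block and averaging, we get
$$W\lesssim\omega\bigl(r(|I|+\ve)\bigr)\lesssim\omega(r)\,(|I|+\ve)^{1/2}.$$
On the other hand, the bound on the kernel gives $W\lesssim\ve^{-2d}r|I|$. We use the first estimate if $|I|\geq\ve^{2d+1}$, and the second one otherwise. In both cases $W\lesssim\omega(r)|I|^\gamma$.
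\v
{\bf 3.} We now apply (\ref{der}) to every block, and estimate its right hand side by Lemmas 2 and 3. The field $Y=\partial_eX^z$ (or $\partial_eX$, in a regular chart) satisfies the assumptions of Lemma~3 with $N\lesssim1$. Choosing $\vp=t-s$ and then $\vp=1$, we obtain
\begin{align}
\|X(t)\|_{C^{1,\alpha(t)}}&\leq M_0+C\bigl(\lambda^{-1}+t^{1/2}\bigr),\label{ap1}\\
\|V(t)-V_0\|_{Lip}&\leq C\bigl(t^{\alpha_0/2}+r_0^{\alpha_0/2}\bigr).\label{ap2}
\end{align}
Here $r_0$ is the largest of the numbers in Lemma~3(i), over all shears. We have
$$\|X^z(s)-X_*\|_{C^0}\leq\eta'+C(t+\ve).$$
Since $X_*$ is continuous and one-to-one on a compact set, $r_0\to0$ as $\eta',t,\ve\to0$. In addition, $\|X(t)-X_0\|_{C^1}\lesssim t$.

First choose $\lambda$ large. Then choose $T\leq\alpha_0/(2\lambda)$ and $\eta'$ small. For all small $\ve$ and $t\leq T$, the above estimates improve (\ref{boot}) to $X\in\U_{\eta/2}$, with bound $M_0+1$. The norms involved depend continuously on time, because $\alpha_0<\alpha_1$. Hence (\ref{boot}) holds on all of $[0,T]$.
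\v
{\bf 4.} The maps $X^\ve(t)$ are bounded in $C^{1,\alpha_0/2}$. By Lemma~2 and (\ref{boot}), the velocities $V^\ve$ are uniformly Lipschitz continuous in $(t,a)$. Along a subsequence, $X^\ve\to X\in\U_\eta$ in $C^1([0,T]\times\Omega)$.

Fix $a$. The blocks of regular charts converge uniformly, and so do those for which (\ref{far}) applies. In the remaining case, (\ref{trans}) shows that for a.e.~$(s,l)$ the point $X(s,a)$ is not on the limiting layer. For such $(s,l)$, the field of the layer converges. These fields are uniformly bounded by Lemma~1. By dominated convergence, $X$ solves (\ref{lag}).
\v
{\bf 5.} To prove uniqueness, let $X,\widetilde X\in\U_\eta$ be two solutions, both bounded in $C^{1,\bar\alpha}$ with $0<\bar\alpha\leq1$. Suppose that their positions and velocities agree at some time, which we take as the origin. We use Section~3 with a new exponent $\alpha_0\leq\min\{\gamma/4,\bar\alpha/16\}$. For $\tau\leq\alpha_0/(2\lambda)$ set
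$$Y\doteq\widetilde X-X,\qquad X^\theta\doteq X+\theta Y,\qquad N\doteq\sup_{s\leq\tau}\|Y(s)\|_{C^{\alpha(s)}} .$$
Then $N\lesssim\tau$, and we may assume $N\leq1$. All the maps $X^\theta$ satisfy (\ref{M}) for some $M$. By (\ref{var}) and Lemma~3(i),
$$\|Y_s\|_{C^0}\lesssim N,\qquad\|Y\|_{C^0}\lesssim\tau N .$$
By interpolation, $\|DY\|_{C^0}\lesssim N^{\bar\alpha/2}$.

Let $X^\theta(s,a)=X^\theta(s,b)$, and define $r$ and $I$ as in step~2. During $I$, the images of $a$ and $b$ stay within distance $Cr(|I|+N^{\bar\alpha/2})$, both under $X$ and under $\widetilde X$. Applying Lemma~2 to the two solutions, we see that $X^\theta$ satisfies {\bf (H)} with $\sigma=N^{\bar\alpha/4}$. Since $Y(0)=0$, (\ref{var}) and (\ref{key}) yield
$$|Y(t,a)-Y(t,\tilde a)|\lesssim N\Bigl[\bigl(\lambda^{-1}+\tau^{1/2}\bigr)h^{\alpha(t)}+N^{\bar\alpha/4}\Bigr].$$
If $h\geq N^2$, then $N^{\bar\alpha/4}\leq N^{\bar\alpha/8}h^{\alpha(t)}$. If $h<N^2$, we use instead the Lipschitz bound
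$$|Y(t,a)-Y(t,\tilde a)|\lesssim h\leq N^{3/2}h^{\alpha(t)}.$$
Altogether,
$$N\leq CN\bigl(\lambda^{-1}+\tau^{1/2}+N^{\bar\alpha/8}\bigr).$$
Taking $\lambda$ large and then $\tau$ small, we conclude that $N=0$. The length $\tau$ does not depend on the starting time. Hence $X=\widetilde X$ on $[0,T]$.
\v
{\bf 6.} The bounds (\ref{boot}) are uniform over all data satisfying (\ref{data}). If a sequence of data converges, the argument of step~4 shows that every subsequence of the solutions has a further subsequence converging to a solution in $\U_\eta$. By step~5 the limit is unique. This proves continuous dependence.\endproof

\section{Stability of shell crossing}
We now show that Theorem~1 carries open sets of cold data into the regime of several streams.
\v
{\bf Theorem 2.} {\it Let $\psi\in C^3(\Omega)$. Assume that the lowest eigenvalue of $D^2\psi$ attains its minimum $-1/T_*<0$ at a single point $a_*$, where it is simple, and that $m(a_*)>0$. Then, for every $\tau>0$ small enough, there exists $\delta>0$ such that the following holds. If
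$$|\kappa|+\|v_0-\nabla\psi\|_{C^2}\leq\delta,$$
then (\ref{VP})--(\ref{cold}) has a solution on $[0,T_*+\tau]$, with bounded force. It is single-stream on $[0,T_*-\tau]$, and afterwards it is the unique continuation given by Theorem~1. At time $T_*+\tau$, there is a nonempty open set of points $x$ through which at least three streams pass, with distinct velocities.}
\v
{\bf Proof. 1.} Set $X^0(t,a)=a+t\nabla\psi(a)$, $X_*=X^0(T_*)$ and $V_*=\nabla\psi$. The symmetric matrix $DX_*$ is positive definite except at $a_*$. Hence $X_*$ is one-to-one on the ball $\Omega$. Since the lowest eigenvalue at $a_*$ is simple,
\begin{equation}\label{det}
\det DX^0(T_*+s,a_*)=-c\,s+O(s^2),\qquad c>0 .
\end{equation}
Thus {\bf (A)} holds. Take $\alpha_1=1/2$, and let $M_0-1$ bound the $C^{1,1/2}$ norm of $(X^0(t),\nabla\psi)$ on $[0,T_*]$. For $\eta$ small, Theorem~1 provides $\eta'$ and $T$. We take $\tau<T/2$ so small that $\tau\|\nabla\psi\|_{C^1}<\eta'/2$.
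\v
{\bf 2.} On $[0,T_*-\tau]$ the maps $X^0(t)$ are uniformly bi-Lipschitz. Consider (\ref{lag}) with $K$ replaced by $K*j_\ve$. As long as $X$ stays close to $X^0$ in $C^{1,1/2}$, the Schauder estimates bound the force in $C^{1,1/2}$, uniformly in $\ve$. For $\delta$ small, a continuity argument gives
$$\|X-X^0\|_{C^{1,1/2}}+\|V-\nabla\psi\|_{C^{1,1/2}}\leq C_\tau\delta\qquad\hbox{on }[0,T_*-\tau].$$
Letting $\ve\to0$, we obtain a single-stream solution which satisfies (\ref{data}) at time $T_*-\tau$. Theorem~1 continues it up to time $T_*+\tau$.
\v
{\bf 3.} By (\ref{class}),
$$DX(T_*+\tau,a_*)=DX^0(T_*+\tau,a_*)+O(\eta\tau)+O(C_\tau\delta).$$
By (\ref{det}), this matrix has negative determinant if $\eta$, then $\tau$, then $\delta$ are small enough.

Fix a small ball $D$ centered at $a_*$, contained in $\{m>0\}$ and in a critical chart. The degree of $X_*$ on $D$ equals $1$ at all points near $X_*(a_*)$. For small $\tau$ and $\delta$, the same is true of the nearby map $X(T_*+\tau)$.

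By the inverse function theorem and Sard's theorem, there is a nonempty open set of regular values near $X_*(a_*)$ having a preimage in $D$ with negative Jacobian. Each of these values must also have at least two preimages with positive Jacobian. The three labels belong to different layers, so their velocities are distinct by (\ref{trans}).\endproof
\v
{\bf Remark 2.} The assumption on $\psi$ is not restrictive. Suppose only that the lowest eigenvalue has a negative minimum at a point $a_*$ where $m>0$, with unit eigenvector $e$. Adding to $\psi$ any small positive multiple of
$$|a-a_*|^4-\tfrac12\bigl(e\cdot(a-a_*)\bigr)^2$$
makes the minimum point unique and the eigenvalue simple. Furthermore, $X(\mu t,a)$ solves (\ref{lag}) with coupling $\mu^2\kappa$ and initial velocity $\mu v_0$. Theorem~2 therefore applies to $\kappa=\pm1$ and any mass, provided the initial velocity is scaled by a large factor.
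\v
For $d=1$, a competing solution needs no regularity at all. We adopt the usual convention $K(0)=0$.
\v
{\bf Theorem 3.} {\it Let $d=1$, and let $f$ be the solution given by Theorem~1 or Theorem~2. Let $\tilde f(t)$ be a weakly continuous family of nonnegative measures, supported in a fixed compact set, which solves (\ref{VP}) in the sense of distributions. If $\tilde f(0)=f(0)$, then $\tilde f=f$.}
\v
{\bf Proof.} We use the superposition principle \cite[Theorem 8.2.1]{AGS}. It states that a weakly continuous, nonnegative solution of a continuity equation with bounded Borel velocity field is the family of time marginals of a measure on integral curves. Hence $\tilde f$ is carried by trajectories $\tilde x(\cdot)$ with $\tilde x''=\kappa(K*\tilde\rho)(\tilde x)$. Almost every one of them starts from $(X_0(a),V_0(a))$ for a unique label $a$, and these labels are distributed according to $m\,da$.

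Let $\delta(t)$ be the essential supremum, over all trajectories, of $\sup_{s\leq t}|\tilde x(s)-X(s,a)|$. Since $K=\frac12\,{\rm sign}$, at times $s\leq t$ the forces acting on $\tilde x(s)$ and on $X(s,a)$ differ by at most
$$\int_{\{b\,;\ |X(s,a)-X(s,b)|\leq2\delta(t)\}}m(b)\,db .$$
We integrate this in time. Regular charts, distant labels and the single-stream interval in Theorem~2 contribute $O(\delta)$. By (\ref{int}), a critical chart contributes
$$\lesssim\int_0^1\min\{1,\delta/r\}\,dr\lesssim\omega(\delta).$$
Hence $|\tilde x'(t)-V(t,a)|\lesssim\omega(\delta(t))$, and $\delta(t)\lesssim\int_0^t\omega(\delta(s))\,ds$. Osgood's lemma gives $\delta\equiv0$.\endproof

\begin{thebibliography}{99}
\bibitem{ACF} L.~Ambrosio, M.~Colombo and A.~Figalli, On the Lagrangian structure of transport equations: the Vlasov--Poisson system, {\it Duke Math. J.} {\bf 166} (2017).
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, {\it Gradient Flows in Metric Spaces and in the Space of Probability Measures}, Birkh\"auser, 2005.
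\bibitem{ASZ} V.~I.~Arnold, S.~F.~Shandarin and Ya.~B.~Zel'dovich, The large scale structure of the universe I, {\it Geophys. Astrophys. Fluid Dynam.} {\bf 20} (1982).
\bibitem{BaC} H.~Bahouri and J.-Y.~Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, {\it Arch. Rational Mech. Anal.} {\bf 127} (1994).
\bibitem{BC} A.~Bressan and G.~Chen, Generic regularity of conservative solutions to a nonlinear wave equation, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 34} (2017).
\bibitem{BHY} A.~Bressan, T.~Huang and F.~Yu, Structurally stable singularities for a nonlinear wave equation, {\it Bull. Inst. Math. Acad. Sinica} {\bf 10} (2015).
\bibitem{BZ} A.~Bressan and Y.~Zheng, Conservative solutions to a nonlinear variational wave equation, {\it Comm. Math. Phys.} {\bf 266} (2006).
\bibitem{C} S.~Colombi, Vlasov--Poisson in 1D for initially cold systems: post-collapse Lagrangian perturbation theory, {\it Mon. Not. R. Astron. Soc.} {\bf 446} (2015).
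\bibitem{GT} D.~Gilbarg and N.~Trudinger, {\it Elliptic Partial Differential Equations of Second Order}, Springer, 1983.
\bibitem{H} M.~Hauray, Mean field limit for the one dimensional Vlasov--Poisson equation, {\it S\'eminaire Laurent Schwartz}, 2012--2013.
\bibitem{LP} P.-L.~Lions and B.~Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system, {\it Invent. Math.} {\bf 105} (1991).
\bibitem{L} G.~Loeper, Uniqueness of the solution to the Vlasov--Poisson system with bounded density, {\it J. Math. Pures Appl.} {\bf 86} (2006).
\bibitem{MMZ} A.~Majda, G.~Majda and Y.~Zheng, Concentrations in the one-dimensional Vlasov--Poisson equations I, {\it Physica D} {\bf 74} (1994).
\bibitem{Mi} E.~Miot, A uniqueness criterion for unbounded solutions to the Vlasov--Poisson system, {\it Comm. Math. Phys.} {\bf 346} (2016).
\bibitem{P} K.~Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data, {\it J. Differential Equations} {\bf 95} (1992).
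\bibitem{R} C.~Rampf, Cosmological Vlasov--Poisson equations for dark matter, {\it Rev. Mod. Plasma Phys.} {\bf 5} (2021).
\bibitem{RFH} C.~Rampf, U.~Frisch and O.~Hahn, Unveiling the singular dynamics in the cosmic large-scale structure, {\it Mon. Not. R. Astron. Soc. Lett.} {\bf 505} (2021).
\bibitem{SCT} S.~Saga, S.~Colombi and A.~Taruya, The gravitational force field of proto-pancakes, {\it Astron. Astrophys.} {\bf 678} (2023).
\bibitem{S} S.~Serfaty, Mean field limit for Coulomb-type flows (appendix with M.~Duerinckx), {\it Duke Math. J.} {\bf 169} (2020).
\bibitem{Z} Ya.~B.~Zel'dovich, Gravitational instability: an approximate theory for large density perturbations, {\it Astron. Astrophys.} {\bf 5} (1970).
\bibitem{ZF} V.~Zheligovsky and U.~Frisch, Time-analyticity of Lagrangian particle trajectories in ideal fluid flow, {\it J. Fluid Mech.} {\bf 749} (2014).
\bibitem{ZM} Y.~Zheng and A.~Majda, Existence of global weak solutions to one-component Vlasov--Poisson and Fokker--Planck--Poisson systems in one space dimension with measures as initial data, {\it Comm. Pure Appl. Math.} {\bf 47} (1994).
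\end{thebibliography}
\end{document}
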